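\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
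\newcommand{\git}{/\!\!/}

\begin{document}
\title{Multiplicities of Whittaker-induced models (the Archimedean case)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $\mathfrak{sl}_2$-triple in a real reductive group, a reductive subgroup of its centralizer, and a symplectic representation of that subgroup determine a model. The Whittaker, Shalika, Bessel and Fourier--Jacobi models are examples. The same data determine a Hamiltonian variety $X$.

For every such model we bound the multiplicity of an irreducible Casselman--Wallach representation by an invariant of commutative algebra. It is obtained by pulling the graded Harish-Chandra module back to a Lagrangian in $X$ fixed by the Cartan involution. We deduce a multiplicity one theorem for strongly tempered models, for all real forms at once and with no case analysis.
\end{abstract}
\maketitle
\tableofcontents

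\section{Introduction}

Let $G$ be a connected reductive group defined over $\R$; complex groups are included by restriction of scalars. Fix an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\g_\R$, possibly zero, a connected reductive $\R$-subgroup $H$ centralizing it, and a real symplectic representation $W$ of $H$. The triple determines a unipotent group $U$. Let $\omega$ be an oscillator representation of $H_\R U$ attached to these data, twisted by an arbitrary character (\S\ref{Osc}). For an irreducible Casselman--Wallach representation $\pi$ of $G_\R$ put
$$m(\pi):=\dim\operatorname{Hom}_{H_\R U}(\pi\widehat\otimes\omega,\C),$$
where only continuous functionals are counted. These are the local models of \cite{BZSV}. The Shalika functionals of \cite{AGJ} are the case $G=GL_{2n}$, $e$ of Jordan type $(2^n)$, $H=GL_n$, $W=0$.

When $e\ne0$, continuity is essential. For instance, a principal series of a split group has one continuous Whittaker functional, while the number of algebraic ones is the order of the Weyl group \cite{Ko}. Our main result converts continuity into algebra.

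The data define a smooth affine Hamiltonian $G$-variety $X$. The Cartan involution, with $\g=\fk\oplus\fp$, fixes a Lagrangian $\Lambda\subset X$. The moment map sends $\Lambda$ to $\fp$, and $\omega$ gives a $K$-equivariant line bundle $\cE$ on $\Lambda$ (\S\ref{Var}). Let $V$ be the Harish-Chandra module of $\pi$, filtered by $U_j(\g)V_0$, where $V_0\neq0$ is any finite-dimensional $K$-stable subspace.

\begin{theorem}\label{Main}
For all data $(G,e,H,W,\omega)$ and all irreducible $\pi$,
$$m(\pi)\le\dim\big(\gr V\otimes_{\C[\fp]}H^0(\Lambda,\cE)\big)^K .$$
\end{theorem}

No sphericity is assumed, and the orbit of $e$ need not be maximal in the wave front set of $\pi$. In the simplest case $H=1$, $W=0$, the right side is the length of $\gr V$ on a slice at the Kostant--Sekiguchi point; see \cite{GS} for the questions surrounding that case.

We evaluate the bound for strongly tempered models. For a cocharacter $\tau$ acting on a space $N$, let $\rho_N(\tau)$ be half the sum of the absolute values of its weights.

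\begin{theorem}\label{Uniq}
Suppose that $\dim X=\dim G+\operatorname{rk}G$ and that
\begin{equation}\label{ST}
2\rho_{\fh}(\tau)<\rho_{\g^e}(\tau)+\rho_W(\tau)\quad\text{for every non-trivial cocharacter $\tau$ of $H$.}
\end{equation}
Then a general fibre of $X\to\g\git G$ consists of a finite number $d$ of orbits, whose stabilizers have a finite order $s$, and
$$m(\pi)\le ds\quad\text{for every irreducible }\pi .$$
In particular, if a general fibre is a single free orbit then $m(\pi)\le1$.
\end{theorem}

The hypotheses depend only on the complexified data, and $W$ need not have an invariant polarization. Condition \eqref{ST} is an inequality of the kind introduced in \cite{BK}, and it is what we mean by strongly tempered. In \cite{MWZ}, which lists many such models, the term is defined through the dual group; we do not go through those tables here. A central torus acting trivially on $X$ has to be divided out before the theorem is applied. Here is one example.

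\begin{corollary}\label{Shal}
Let $e$ have type $(2^n)$. Then $m(\pi)\le1$ for all $\pi$ and all twists in the following cases.
\begin{enumerate}
\item $G_\R=GL_{2n}(F)$, $H_\R=GL_n(F)$, $W=F^n\oplus(F^n)^*$, with $F=\R$ or $\C$.
\item $G_\R=U(n,n)$, $H_\R=U(p,n-p)$, $W=\C^n$.
\end{enumerate}
In particular, Shalika functionals twisted by any character are unique.
\end{corollary}

The last assertion is the theorem of \cite{AGJ}, extended to twists in \cite{CS}. Our proof does not pass through linear periods.

Archimedean uniqueness theorems have usually been proved one family at a time, by a study of invariant distributions or by reduction to a known family. See \cite{Sh,AG,SZ,JSZ1,JSZ2,LS} and, recently, \cite{Ge,GMZ,We}. For $e=0$, Theorem \ref{Main} is a standard filtration argument. Such arguments are used in \cite{LXY} and in \cite{Ja}. The latter combines them with Koszul complexes and local cohomology to treat certain cohomologically induced modules for reductive pairs, and it is the earlier work closest to our \S\ref{SecUniq}.

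\subsection{Structure of the proof}
We evaluate a continuous functional along the ray $a_t=\exp(\frac12h\log t)$. An Agmon estimate \cite{Ag} shows that it decays at the rate $e^{-St}$, where $S=(e,f)$. Exterior complex scaling \cite{Si} and Holmgren's theorem show that no non-zero functional decays faster. At this rate the functional concentrates at the point $E=-h-i(e+f)\in\fp$. If there were too many functionals, a quantitative Nakayama lemma at $E$ would force their exterior product to decay too fast. This gives Theorem \ref{Main}.

For Theorem \ref{Uniq} we take for $V_0$ the lowest $K$-types. Teleman's theorem replaces the bound by a fibre of a module of covariants. That module is Cohen--Macaulay, by a version of a theorem of Van den Bergh, so the fibre can be computed at a general point.

\subsection{Structure of the paper}
Definitions are collected in \S\ref{Prel}. The decay rate is determined in \S\ref{SecDecay}, and Theorem \ref{Main} is proved in \S\ref{SecSlice}. The invariant theory that we need is in \S\ref{SecCov}. Theorem \ref{Uniq} and its corollary are proved in \S\ref{SecUniq}.

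\section{Preliminaries and notation}\label{Prel}

\subsection{Notation}
\begin{itemize}
\item Algebraic groups are identified with their complex points, and Lie algebras are complex. The subscript $\R$ denotes real points.
\item We choose a Cartan involution $\theta$ with $\theta e=-f$ and $\theta H=H$. We put $K=G^\theta$ and $\Gamma=K_\R\cap H$.
\item We fix the trace form $(\,,)$ of a faithful real representation, so that $|Y|^2=-(Y,\theta\bar Y)$ is positive definite. It identifies $\g$ with $\g^*$.
\item We write $\g_j$ for the eigenspaces of $h$. We use the real groups $U=\exp\g_{\ge1,\R}$, $U_2=\exp\g_{\ge2,\R}$, $M=Z_{G_\R}(h)$ and $P=MU$.
\item We put $a_t=\exp(\frac12h\log t)$, $S=(e,f)=|f|^2=\frac12(h,h)$, and $E=-h-i(e+f)$.
\item If $e\ne0$, we let $b$ be the positive character of $P$ with differential $(h,\cdot)/S$, extended to $G_\R$ by right $K_\R$-invariance. Thus $b(a_t)=t$. Its kernels in $P$ and $M$ are $P_0$ and $M_0$.
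\item The letter $C$ denotes various constants.
\end{itemize}

\subsection{The oscillator representation}\label{Osc}
Put $\widetilde W=\g_{1,\R}\oplus W$, with the form $(f,[Y,Z])$ on the first summand. Let $\omega$ be the smooth Schr\"odinger representation of its Heisenberg group. The Jacobi group $J=Mp(\widetilde W)\ltimes\mathrm{Heis}(\widetilde W)$ acts on it. So does $U$, with $\omega(Y)=i(f,Y)$ for $Y\in\g_{\ge2}$. We twist the action of the double cover of $H_\R$ by a character so that it descends to $H_\R$. We assume that this is possible, and fix any such twist.

Choose $\Gamma$-invariant positive complex structures on $\g_{1,\R}$ and on $W$, the second one inducing $\theta$ on the image of $H$. They give a vacuum vector $\varphi_0$, an orthonormal basis of Hermite functions, and Sobolev norms $\|\varphi\|_N$. Let $\widetilde W^+=\g_1^+\oplus W^+\subset\widetilde W^*_\C$ be the common kernel of the annihilation operators. The span of the Hermite functions, filtered by degree, has graded module $\C[\widetilde W^+]\otimes\varphi_0$.

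For $Y\in\fh$ the operator $\omega(Y)$ is quadratic in the Heisenberg operators. Its symbol is a quadratic form $\mu_Y$ on $\widetilde W_\C^*$.

\subsection{The varieties $X$ and $\Lambda$}\label{Var}
The element $E\in\fp$ is $G$-conjugate to $e$. We have $\fp=[\fk,E]\oplus\fp^{\bar E}$ and
$$\dim[\fk,E]=\tfrac12\dim[\g,E]=\dim\g_{\ge2}+\tfrac12\dim\g_1.$$
Let $\Sigma=E+\g^{\bar E}$ be the Slodowy slice. Put
\begin{gather*}
X_0=\{(x,w)\in\Sigma\times W^*_\C:\ (x,Y)+\mu_Y(w)=0\ \text{ for all }Y\in\fh\},\qquad X=G\times^HX_0,\\
\Lambda_0=X_0\cap(\fp\times W^+),\qquad\Lambda=K\times^{K\cap H}\Lambda_0 .
\end{gather*}
The character of $\Gamma$ on $\C\varphi_0$ defines the line bundle $\cE$ on $\Lambda$.

The variety $X$ is the symplectic reduction of $G\times\Sigma\times W_\C^*$ by $H$, and its moment map is $\mu(g,x,w)=gx$. Let $\theta$ act on $X$ through $\theta$ on $G$, through $-\theta$ on $\Sigma$, and by $1$ on $W^+$ and $-1$ on $\overline{W^+}$. This involution is anti-symplectic, it satisfies $\mu\theta=-\theta\mu$, and $\Lambda$ is a union of components of its fixed locus.

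The Kazhdan action of $\C^\times$ on $\Sigma$ is the product of the dilation of weight $2$ and a cocharacter of $K$. It fixes $E$ and has weights $\ge2$. The part of weight $2$ is the centralizer $\mathfrak r\supset\fh$ of the triple. We give $W_\C^*$ weight $1$. The equations of $X_0$ determine the $\fh$-component of $x$, so $X_0\cong(\g^e/\fh)\oplus W_\C$ is a positively graded representation of $H$. Hence
$$\dim X=\dim\g+\dim\g^e+\dim W-2\dim\fh,$$
and \eqref{ST} says that
\begin{equation}\label{ST2}
\rho_{T_yX}(\tau)>\rho_\g(\tau)\quad\text{whenever a non-trivial cocharacter $\tau$ of $G$ fixes $y\in X$.}
\end{equation}
If $y\in\Lambda$ and $\tau$ is in $K$, then $\rho_{T_yX}=2\rho_{T_y\Lambda}$.

\subsection{Admissible representations}\label{Adm}
We use moderate growth and the analyticity of $K$-finite vectors \cite[Chapter 11]{Wa} in the following form. If $\xi$ is a continuous functional on $\pi\widehat\otimes\omega$, there is $N$ such that for $v\in V$
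$$|\xi(\pi(g\exp Y)v\otimes\varphi)|\le C_v\|g\|^N\|\varphi\|_N .$$
Here the left side is continued holomorphically to $Y$ in a ball of $\g$ that does not depend on $g$ and $\varphi$.

\section{Decay of continuous functionals}\label{SecDecay}

Throughout this section:
\begin{itemize}
\item $e\ne0$, and $\pi,V,V_0$ are as in the introduction;
\item $\xi$ is a continuous $U$-invariant functional on $\pi\widehat\otimes\omega$.
\end{itemize}

\begin{theorem}\label{Liou}
Suppose that for some $c>S$ and $\delta>0$ we have
$$|\xi(\pi(ma_t)v\otimes\varphi)|\le Ce^{-ct}$$
for all $t\ge1$, all $m$ near $1$ in $M_0$, all $v$ in a basis of $V_0$, and all Hermite functions $\varphi$ of degree at most $\delta t$. Then $\xi=0$.
\end{theorem}

We start with an estimate in the opposite direction.

\begin{lemma}\label{Agm}
Let $v\in V$.
\begin{enumerate}
\item For each $c<S$ we have $|\xi(\pi(a_tg)v\otimes\varphi)|\le C\|\varphi\|_Ne^{-cb(g)t}$, for $t\ge1$ and $g$ in a compact set.
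\item For $0<\eps<\frac12$, the function $t\mapsto\xi(\pi(ma_t)v\otimes\varphi)$ extends holomorphically to
$$|\arg t|<\pi/2-\eps,\qquad|t|>\eps^{-C},$$
and is bounded there by $\eps^{-C}\|\varphi\|_N$. The extension is continuous in $m$, and $C$ is uniform in $\eps$ and in $m$ from a compact subset of $M_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may suppose that $v\in V_0$. Let $F(g)\in V_0^*$ be the functional $v\mapsto\xi(\pi(g)v\otimes\varphi)$.

\emph{The equation.} A unit vector $Y\in\g_{j,\R}$, $j>0$, contributes
$$2Y^2-2Y(Y+\theta Y)+[Y,\theta Y]$$
to the Casimir element, and $\fk$ acts on $F$ by constant matrices. Put $t=e^y$ and regard $F(pa_t)$ as a function of $y\in\R$ and $p\in P_0$. The Casimir equation becomes
\begin{equation}\label{Cas}
\partial_y^2F+\sum_je^{k_jy}Z_j^2F=B\partial_yF+\sum_je^{k_jy/2}B_jZ_jF+B_0F .
\end{equation}
The $B$'s are constant matrices. The $Z_j\in\g_{k_j,\R}$ are left invariant vector fields on $P_0$, with $k_j\in\{0,1,2\}$; higher weights act by zero. The fields with $k_j=2$ act as multiplication by imaginary functions, and at $p=um$
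$$-\sum_{k_j=2}Z_j^2=q(m):=S|\Ad(m)^{-1}f|^2 .$$
We have $q\ge q(1)=S^2$ on $M_0$. Indeed, for $Y\in\g_0\cap\fp_\R$ the function $r\mapsto\log|\Ad(\exp rY)f|^2$ is convex, and its derivative at $0$ is $-2(Y,h)/S$.

\emph{The spaces.} Let $\mathcal H$ be the $L^2$-space of $V_0^*$-valued functions on $P_0$ with the same left $U_2$-equivariance as $F$. We use the right Haar measure on $P_0/U_2$, multiplied by a large negative power of a smooth algebraic norm. The derivatives of $F$ that occur below then lie in $\mathcal H$, with norms at most $Ce^{Cy}\|\varphi\|_N$ for $y\geq 0$. The operators $Z_j+Z_j^*$ are bounded, and they vanish if $k_j=2$.

Let $\mathcal D$ be the completion of the test sections supported in $y>y_0$ for the norm
$$\|u\|_{\mathcal D}^2=\int\Big(\|\partial_yu\|^2+\sum e^{k_jy}\|Z_ju\|^2\Big)dy\ \ge\ S^2\int e^{2y}\|u\|^2dy .$$

\emph{Complex scaling.} Choose a smooth non-decreasing function $\kappa$, equal to $0$ for $y\le y_0+1$ and to $1$ for $y\ge y_1=y_0+C\log(1/\eps)$, with
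$$\kappa'\le(1+\eps-\kappa)/10,\qquad|\kappa''|\le1.$$
For $|\re w|<\eps$ and $|\im w|<\pi/2-\eps$, let $L_w$ be the operator obtained from \eqref{Cas} by substituting $y+w\kappa(y)$ for $y$.

The sesquilinear form of $-e^{-w\kappa}L_w$ is bounded on $\mathcal D$ and holomorphic in $w$. Its principal coefficients are $e^{-w\kappa}(1+w\kappa')^{-2}$ and $e^{(k_j-1)w\kappa}$. Their arguments are at most $\pi/2-\eps/2$ in absolute value. All other terms contribute $O(e^{-y_0/2})\|u\|_{\mathcal D}^2$. So, with $e^{y_0/2}=C/\eps$, the real part of the form is at least $C^{-1}\eps\|u\|^2_{\mathcal D}$.

The form stays coercive after conjugation by $\exp(ce^y)$ if $|c|$ is small compared with $\eps$. For $w=0$, conjugation changes its real part by $-c^2\int e^{2y}\|u\|^2dy$ and by terms of lower order. In that case it stays coercive for any $|c|<S$, once $y_0$ is large.

Multiply $F$ by a cutoff that vanishes near $y_0$ and equals $1$ for $y\ge y_0+1$. For real $w$, the substitution turns the product into a solution $u_w$ of $L_wu_w=\phi$. Here $\phi$ is supported in $[y_0,y_0+1]$ and does not depend on $w$. Also $\exp(ce^y)u_w\in\mathcal D$ for $c<0$. By the Lax--Milgram lemma the solution is unique in this weighted space. It therefore coincides with the solution in each of the smaller spaces with $c\ge0$ where coercivity holds.

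\emph{Conclusion.} For $w=0$ we get $\int\exp(2ce^y)\|F\|^2dy\le C\|\varphi\|_N^2$ over $y\ge0$, for every $c<S$.

For $c=0$ we get a holomorphic continuation $u_w=L_w^{-1}\phi$ of norm at most $\eps^{-C}\|\varphi\|_N$. It satisfies $\partial_wu_w=\partial_yu_w$ for $y>y_1$, because it does so for real $w$. Thus $F$ extends to a holomorphic $\mathcal H$-valued function on $\re y>y_1$, $|\im y|<\pi/2-\eps$. The mean value inequality bounds it by $\eps^{-C}\|\varphi\|_N$ at distance $\eps$ from the boundary.

Both conclusions apply to the right derivatives of $F$, which are functions of the same kind. Sobolev's inequality on $P/U_2$ now gives (1) and (2). In (1), the polynomial factors coming from the weight are absorbed by increasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Liou}]
For $x=(m,\gamma)\in M_0\times J$ let $F(t,x)\in V_0^*$ be the functional $v\mapsto\xi(\pi(ma_t)v\otimes\gamma\varphi_0)$. For $\gamma$ near $1$, the component of degree $k$ of the Gaussian $\gamma\varphi_0$ has Sobolev norm $O(2^{-k})$. Apply the hypothesis for $k\le\delta t$ and Lemma \ref{Agm}(1) for $k>\delta t$. After decreasing $c>S$, we get $|F|\le Ce^{-ct}$ on a coordinate ball $\mathcal B$ around $1$. We shrink $\mathcal B$ so that $q<c^2$ on it.

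For $Z\in\g_{1,\R}$, invariance under $U$ replaces the right derivative along $Z$ by $-t^{1/2}\omega(\Ad(m)Z)$, applied to $\gamma\varphi_0$. The operator $\omega(\Ad(m)Z)$ is a real vector field on $J$, and its square is $i$ times a real vector field on $J$. So \eqref{Cas} takes the form
\begin{equation}\label{Cas2}
\Big((t\partial_t)^2-t^2q+\sum_{k_j=0}Z_j^2+it\mathcal A+t^{1/2}\mathcal A'+\mathcal A''\Big)F=0 .
\end{equation}
Here $\mathcal A$ is a real vector field in $x$, the matrix operator $\mathcal A'$ has order one in $x$, and $\mathcal A''$ is a combination of $1,t,t\partial_t$ and vector fields in $x$. All coefficients are analytic in $x$ and independent of $t$.

Put
$$\Phi(z,x)=\int_1^\infty e^{zt}\,\big(F,\ t^{1/2}F\big)\,\frac{dt}t .$$
For $x\in\mathcal B$ this is holomorphic in $\re z<c$. By Lemma \ref{Agm}(2) we may rotate the contour. So $\Phi$ extends to $z\in\C\setminus[0,\infty)$, and
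\begin{equation}\label{Gr}
\log|\Phi(z,x)|\le C|z|\alpha^{-C}\qquad(|z|\ge1),
\end{equation}
where $\alpha$ is the angle between $z$ and the positive axis.

For $\re z<0$, the function $\Phi$ is also holomorphic in $x$, by \S\ref{Adm}. By Bernstein's theorem on separately analytic functions, it extends near each point of $(0,\infty)\times\mathcal B$ to the wedges $|\im z|>C|\im x|$. (Expand in Chebyshev polynomials in $x$, and apply the two constants theorem to the coefficients.) Its jump across the real axis is therefore a hyperfunction $T(\sigma,x)$ on $(0,\infty)\times\mathcal B$, supported in $\sigma\ge c$.

The transform takes $t$ to $\partial_z$ and $t\partial_t$ to $-z\partial_z$, up to boundary terms that are entire in $z$. Hence \eqref{Cas2} and its product with $t^{1/2}$ give a homogeneous square system of order two for $T$. Its principal symbol at the covector $(\zeta_0,\zeta)$ is triangular. Up to sign, the diagonal entries are
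$$(\sigma^2-q)\zeta_0^2+\sum_{k_j=0}\langle Z_j,\zeta\rangle^2+i\zeta_0\langle\mathcal A,\zeta\rangle .$$
This is non-zero for real covectors with $\zeta_0\ne0$ when $\sigma\ge c$.

Suppose that $T\ne0$. Let $\beta$ be an analytic function on $\mathcal B$ tending to $+\infty$ at the boundary. Then $\sigma+\beta(x)$ attains a minimum on the support of $T$, and its level surface there is non-characteristic. This contradicts Holmgren's theorem, which says that a hyperfunction solution vanishing on one side of a non-characteristic surface vanishes near it \cite[Chapter III, \S2.1]{SKK}.

So $T=0$, and $\Phi(\cdot,x)$ is entire. By \eqref{Gr}, the subharmonic functions $R^{-1}\log|\Phi(Rz,x)|$, $R\ge2$, are at most $C|\im z|^{-C}$ on $\frac12<|z|<2$. The logarithm of this majorant is integrable, so by the Levinson--Sj\"oberg theorem \cite{Do} they are uniformly bounded above on $|z|=1$. Thus $\Phi$ has exponential type. By the Paley--Wiener theorem, $F(t,x)=0$ for large $t$.

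By analyticity, $\xi(\pi(m)v\otimes\gamma\varphi_0)=0$ for all $m$ in the identity component of $M$, all $\gamma\in J$ and all $v\in V_0$. The vectors $\gamma\varphi_0$ span a dense subspace of $\omega$. Using $U$ and $K_\R$, we get $\xi(\pi(g)v\otimes\varphi)=0$ for all $\varphi$ and all $g$ near $1$. Since $V=U(\g)V_0$, this gives $\xi=0$.
\end{proof}

\section{Localization at the Kostant--Sekiguchi point}\label{SecSlice}

We now prove Theorem \ref{Main}. Define polynomials in $(x,w)\in\g\times\widetilde W^*_\C$ by
$$r_Y=\begin{cases}(x-E,Y)&Y\in\g_{\ge2},\\(x,Y)+w(Y)&Y\in\g_1,\\(x,Y)+\mu_Y(w)&Y\in\fh .\end{cases}$$
Let $\mathcal M$ be the quotient of $\gr V\otimes\C[\widetilde W^+]\otimes\varphi_0$ by all the $r_Y$, and put $\cC=\mathcal M^\Gamma$.

If $e=0$, then $\cC$ is the space on the right side of Theorem \ref{Main}, by Frobenius reciprocity. Filter the tensor product of $V$ and the span of the Hermite functions, giving $\g$ degree $2$ and $W$ degree $1$. The graded space of its $(\fh,\Gamma)$-coinvariants is a quotient of $\cC$, and the theorem follows. From now on $e\ne0$.

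We use the coordinates $\zeta=(x-E,w)$. Let $\fm\subset\C[\zeta]^\Gamma$ be the ideal of the origin. The module $\mathcal M$ is a quotient of $\cS=\C[\zeta]\otimes V_0\otimes\varphi_0$. We norm $\cS$ by the sum of the absolute values of the coefficients.

\begin{lemma}\label{Slice}
For every $k$, $\ \dim\cC/\fm^k\cC\le\dim\big(\gr V\otimes_{\C[\fp]}H^0(\Lambda,\cE)\big)^K$.
\end{lemma}

\begin{proof}
Let $\g_1^-\subset\g_1$ be the space of annihilation operators. The equations $r_Y=0$ with $Y\in\g_{\ge1}$ cut out a copy of $\Sigma'\times W^+$ in $\fp\times\widetilde W^+$, where
$$\Sigma'=E+\fp\cap(\g_{\ge2}+\g_1^-)^\perp .$$

We claim that $T_E\Sigma'$ is complementary to $[\fk,E]$. The dimensions agree. Passing to orthogonal complements, it suffices to show that an element $x\in\fp^E$ with components $x_0=0$ and $x_1\in\g_1^-$ is zero.

Decompose $\g$ under the triple. In the space of binary forms of degree $k$ in $A,B$, with $e=A\partial_B$ and $f=B\partial_A$, the kernel of $E$ is spanned by $(A+iB)^k$. So $x_0=0$ kills the isotypic parts with even $k$. On the part with $k=2n-1$ we find
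$$[f,x_1]=-inx_{-1}=in\,\theta x_1 .$$
The Hermitian form $-i(f,[Y,\bar Y])$ takes the value $-n|x_1|^2$ on this part, and different parts are orthogonal. On $\g_1^-$ the same form equals $\|\omega(Y)^*\varphi_0\|^2\ge0$. Hence $x_1=0$ and $x=0$, as claimed. We note for later use that
\begin{equation}\label{Tan}
\fp^{\bar E}\cong T_E\Sigma'\cong(\g_0\cap\fp)\oplus\g_1^+\quad\text{as representations of }\Gamma .
\end{equation}

Choose a $\Gamma$-stable complement to $\fk^E$ in $\fk$. The implicit function theorem gives a unique germ $Z(x)$ with values in it such that $Z(E)=0$ and $j(x)=\Ad(\exp Z(x))x$ maps $\Sigma\cap\fp$ to $\Sigma'$. The map $j$ is a $\Gamma$-equivariant isomorphism of germs at $E$, and it is the identity on $E+\mathfrak r\cap\fp$. Since $\gr V$ is $K$-equivariant, $j$ identifies its restrictions to the two germs.

So the completion of $\mathcal M$ at the origin is the quotient of the completion of
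$$\mathcal M_0=\gr V|_{\Sigma\cap\fp}\otimes\C[W^+]\otimes\varphi_0$$
by the functions $j^*r_Y$, $Y\in\fh$. The module $\mathcal M_0$ has a Kazhdan grading. The lowest term of $j^*r_Y$ has degree $2$ and equals $(x,Y)+\mu_Y(w)$ with $w\in W^+$, because the contribution of $\g_1^+$ has degree at least $4$. These terms are the equations of $\Lambda_0$.

Therefore the $\Gamma$-invariants of any truncation of $\mathcal M$ at the origin have dimension at most
$$\dim(\mathcal M_0|_{\Lambda_0})^\Gamma=\dim\big(\gr V\otimes_{\C[\fp]}H^0(\Lambda,\cE)\big)^K .$$
Finally, $\cC/\fm^k\cC$ is a quotient of such a space of invariants, since homogeneous elements of $\cS^\Gamma$ of high degree lie in $\fm^k\cS^\Gamma$.
\end{proof}

Put $\hbar=1/t$. Given a continuous $H_\R U$-invariant $\xi$, define a function of $Y=(Y_1,Y_2)\in\g_\R\oplus\widetilde W$ with values in $V_0^*$ by
$$u_t(Y)(v)=e^{St-t(E,Y_1)}\,\xi\big(\pi(a_t\exp Y_1)v\otimes e^{\sqrt t\,\omega(Y_2)}\varphi_0\big).$$
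For $q\in\cS$ put $\ell_t(q)=(q(\hbar\partial)u_t)(0)$. This is a $\Gamma$-invariant functional on $\cS$. In the next two lemmas $\xi$ may vary with $t$ in a bounded subset of a finite-dimensional space.

\begin{lemma}\label{Conc}
For every $\eta>0$ there is $\delta>0$ such that $|\ell_t(\zeta^\alpha\otimes v)|\le\eta^{|\alpha|}e^{o(t)}$, uniformly for $|\alpha|\le\delta t$ and $v$ in a basis of $V_0$.
\end{lemma}

\begin{proof}
Put $D_Y=\hbar Y-(E,Y)$ for $Y\in\g$. The number $e^{-St}\ell_t(\zeta^\alpha\otimes v)$ is an average of terms
$$\xi\big(\pi(a_t)D_{Y_1}\cdots D_{Y_n}v\otimes\varphi\big),\qquad\varphi=\hbar^{k/2}\omega(w_1)\cdots\omega(w_k)\varphi_0,\quad n+k=|\alpha| ,$$
where the $Y_i$ and $w_i$ belong to fixed real bases. We have $\|\varphi\|_N\le t^C(C\delta)^{k/2}$. It remains to estimate the effect of the $D_Y$.

Let $F(g)=\xi(\pi(a_tg)v'\otimes\varphi)$, with $v'\in V$ arbitrary. Let $\|F\|_r$ be the $L^2$-norm of $e^{tSb}F$ on the ball of radius $r$ around $1$. The differential of $Sb$ at $1$ is $-\re E$. So for real $Y$ we have $D_Y^*=-D_Y+O(r)$ with respect to this weight.

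Since $(E,E)=0$, the Casimir equation in orthonormal bases reads
$$\Big(\sum_{\fp}D_Y^2-\sum_\fk D_Y^2-2D_h-4iD_e+2iD_{e-f}\Big)F=O(\hbar^2)F .$$
Here $e-f\in\fk$. Left equivariance under $U_2$ gives $|D_eF|\le Cr(|F|+\sum|D_YF|)$. Pair the equation with $F$ times the square of a cutoff of width $r'$, and take real parts. The term with $D_h$ is skew up to $O(\eps)$, where $\eps=r+\hbar/r'\le1$. We obtain
\begin{equation}\label{En}
\sum_\g\|D_YF\|_{r-r'}\le C\eps^{1/2}\|F\|_r+C\eps^{-1/2}\sum_\fk\|D_YF\|_r ,
\end{equation}
with $C$ independent of $v'$.

For $n\le\delta t$ put $r_n=\sqrt\delta\,(1-n/(2\delta t))$. Let $c_n$ be the maximum of $\|F\|_{r_n}$ over the vectors $v'=D_{Y_1}\cdots D_{Y_n}v$. If $Y\in\fk$, we can commute $D_Y=\hbar Y$ through such a word, since $\fk V_0\subset V_0$. This gives $\|D_YF\|_{r_n}\le C(n+1)\hbar(c_n+c_{n-1})$. As $\eps$ is comparable with $\sqrt\delta$, \eqref{En} yields
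$$c_{n+1}\le C\delta^{1/4}c_n+C\delta^{3/4}c_{n-1},\qquad\text{hence}\qquad c_n\le(C\delta^{1/4})^nc_0 .$$
By Lemma \ref{Agm}(1), $c_0\le e^{o(t)}\|\varphi\|_N$. Sobolev's inequality on the ball of radius $\hbar$ turns these bounds into bounds for $e^{St}|F(1)|$, at the cost of a power of $t$ and a bounded number of derivatives. Taking $\delta$ small proves the lemma.
\end{proof}

We may assume that the right side of Theorem \ref{Main} is finite. Put $n_0=\max_k\dim\cC/\fm^k\cC$. By Lemma \ref{Slice}, it is enough to show that $m(\pi)\le n_0$. We have $\fm^{n_0}\cC=\fm^{n_0+1}\cC$. Choose $b_1,\dots,b_{n_0}\in\cS^\Gamma$ lifting a basis of $\cC/\fm^{n_0}\cC$.

\begin{lemma}\label{Nak}
Suppose that $\ell_t(b_i)=0$ for all $i$ and $t$. Then there are $\delta,\delta_1>0$ such that, for large $t$,
$$|\ell_t(q)|\le C^{\deg q+1}\|q\|e^{-\delta_1t}\qquad\text{for all }q\in\cS\text{ with }\deg q\le\delta t .$$
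\end{lemma}

\begin{proof}
Let $p_i$ be homogeneous generators of positive degree of the algebra $\C[\zeta]^\Gamma$, and $g_j$ homogeneous generators of the module $\cS^\Gamma$. Put
$$a_n=\max_{|\gamma|=n,\ j}|\ell_t(p^\gamma g_j)|.$$

\emph{Step 1. Every $q\in\cS^\Gamma$ of degree at most $D$ is a combination of the $p^\gamma g_j$ with $|\gamma|\le D$, in which the absolute values of the coefficients sum to at most $C^{D+1}\|q\|$.}

View elements of $\cS$ as polynomials that are linear in an extra vector variable. Complete the $p_i,g_j$ to bihomogeneous generators of the invariant ring in all the variables, adding only generators of degree at least two in the extra variable. They embed the categorical quotient in an affine space. Every compact subset of the quotient is the image of a compact set, by the Kempf--Ness theorem. So $q$ is bounded on it by $C^{D+1}\|q\|$. By Cartan's Theorem B and the open mapping theorem, $q$ extends to an entire function with such a bound on the polydisc of radius $2$. Keep the Taylor terms of the bidegrees that occur in $q$.

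\emph{Step 2. The equations for $u_t$.} Invariance of $\xi$ shows that $\xi\circ(\pi(a_t)\otimes1)$ kills the images of the operators
$$\hbar Y-(E,Y)\ \ (Y\in\g_{\ge2}),\qquad\hbar Y+\hbar^{1/2}\omega(Y)\ \ (Y\in\g_1),\qquad\hbar Y+\hbar\,\omega(Y)\ \ (Y\in\fh).$$
The annihilation operators kill $\varphi_0$. There are also finitely many relations in $V$ whose leading terms generate the kernel of $\C[\g]\otimes V_0\to\gr V$.

In the coordinates $Y$, these give finitely many equations $\sum_\beta c_\beta(\hbar\partial)^\beta u_t=0$. The $c_\beta$ are analytic near $Y=0$ and polynomial in $\hbar^{1/2}$. The symbols of the equations at $Y=0$, $\hbar=0$ generate the kernel $\mathcal R$ of $\cS\to\mathcal M$. We may take the span of the equations to be $\Gamma$-stable.

Consequently each $z\in\mathcal R^\Gamma$ gives a $\Gamma$-invariant equation
$$\sum_\alpha Y^\alpha z_\alpha(\hbar\partial)u_t=0,$$
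where the $z_\alpha\in\cS$ have bounded degree, $\|z_\alpha\|\le C^{|\alpha|+1}$, and $z_0=z+O(\hbar^{1/2})$. Apply $p^\gamma(\hbar\partial)$ with $|\gamma|=n\le\delta t$, and evaluate at $0$:
$$\ell_t(p^\gamma z_0)=-\sum_{k=1}^{Cn}\hbar^k\,\ell_t\Big(\sum_{|\alpha|=k}\partial^\alpha(p^\gamma)\,z_\alpha\Big).$$
Expand $p(\zeta+\zeta')^\gamma$ in powers of $p(\zeta+\zeta')-p(\zeta)$. The inner sum becomes
$$\sum_{|\beta|\le k}\binom\gamma\beta p^{\gamma-\beta}z_{\beta,k},$$
where $z_{\beta,k}\in\cS^\Gamma$ has degree at most $Ck$ and norm at most $(Ck)^k$. The binomial coefficients with $|\beta|=i$ sum to at most $n^i/i!$. For $i\le k\le Cn$ we have $k^kn^i/i!\le(Cn)^k$. By Step 1,
\begin{equation}\label{Rel}
|\ell_t(p^\gamma z)|\le C\hbar^{1/2}\max_{n\le i\le n+C}a_i+\sum_{k=1}^{Cn}(C\delta)^k\max_{n-k\le i\le n+Ck}a_i .
\end{equation}

\emph{Step 3. Absorption.} Each $p^\gamma g_j$ with $|\gamma|\le n_0$ is the sum of a combination of the $b_i$, a combination of elements $p^\beta g_l$ with $|\beta|>n_0$, and an element $z\in\mathcal R^\Gamma$. The $b_i$ are not needed if $|\gamma|=n_0$. Fix these finitely many identities. For $|\gamma|>n_0$ we multiply one of them by a monomial in the $p_i$.

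For $|\gamma|\le\delta t$, all indices in these identities and in \eqref{Rel} are at most $C_1\delta t$ when $t$ is large, with $C_1$ independent of $\delta$. Given $\eta<1$, Lemma \ref{Conc} lets us take $\delta$ so small that $a_i\le(\eta/2)^ie^{o(t)}$ for $i\le C_1\delta t$. Put
$$A=\max_{i\le\delta t}a_i\eta^{-i},\qquad A'=A+2^{-\delta t}e^{o(t)} .$$
Then $a_i\le\eta^iA'$ for all $i\le C_1\delta t$. The identities and \eqref{Rel} give
$$A\le C\big(\eta+\eta^{-n_0}(\hbar^{1/2}+\delta/\eta)\big)A',$$
provided that $\delta/\eta$ is small, with $C$ independent of $\eta$ and $\delta$. Choose $\eta$ small, then $\delta$ small, then $t$ large. We get $A\le A'/2$, so $A\le2^{-\delta t}e^{o(t)}$.

Averaging over $\Gamma$ does not change $\ell_t(q)$, and it multiplies $\|q\|$ by at most $C^{\deg q+1}$. The lemma now follows from Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Suppose that $\xi_0,\dots,\xi_{n_0}$ are linearly independent continuous invariant functionals. Declare them orthonormal. For each $t$ choose a unit vector $\xi^{(t)}$ in their span for which all the $\ell_t(b_i)$ vanish.

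Let $\varphi$ be a Hermite function of degree $k\le\delta_2t$, and consider
$$Y\mapsto e^{St-t(E,Y)}\xi^{(t)}(\pi(a_t\exp Y)v\otimes\varphi).$$
Write $\varphi$ in terms of creation operators and apply Lemma \ref{Nak}. The Taylor term of order $n\le\delta_2t$ is at most
$$C\,\frac{(Ct|Y|)^n}{n!}\Big(\frac{(Ct)^k}{k!}\Big)^{1/2}e^{-\delta_1t}.$$
The middle factor is at most $e^{\delta_1t/4}$ if $\delta_2$ is small. By \S\ref{Adm} the function is bounded by $e^{Ct}$ on a fixed complex ball, so the remaining Taylor terms sum to at most $e^{Ct}(C|Y|)^{\delta_2t}$. Hence there are $\delta_3>0$ and a neighbourhood of $1$ in $G_\R$, independent of $t$, on which
\begin{equation}\label{Fast}
|\xi^{(t)}(\pi(a_tg)v\otimes\varphi)|\le Ce^{-(S+\delta_3)t}.
\end{equation}

Now consider the group $G^{n_0+1}$ with the diagonal triple, whose constant is $(n_0+1)S$. The alternating tensor $\Xi=\xi_0\wedge\dots\wedge\xi_{n_0}$ is a non-zero continuous $U^{n_0+1}$-invariant functional on the tensor power of $\pi\widehat\otimes\omega$. Up to a scalar of modulus one, it can be computed in any orthonormal basis. Use a basis containing $\xi^{(t)}$.

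On a pure tensor, $\Xi$ is a determinant. One row satisfies \eqref{Fast}, and the others satisfy Lemma \ref{Agm}(1). So, near the identity, $\Xi$ decays at a rate greater than $(n_0+1)S$. This contradicts Theorem \ref{Liou}.
\end{proof}

\section{Modules of covariants}\label{SecCov}

Let a reductive group $R$ act on a smooth variety $Y$, with canonical bundle $\Omega_Y$, and let $\cG$ be an equivariant vector bundle. For a cocharacter $\tau$ fixing $y\in Y$, consider the condition
\begin{equation}\label{Win}
\text{all weights of $\tau$ on }(\cG\otimes\Omega_Y^{-1/2})_y\text{ are less than }\rho_{T_yY}(\tau)-\rho_{\operatorname{Lie}R}(\tau).
\end{equation}
We call $\cG$ \emph{small} if this holds for all non-trivial $\tau$ and all their fixed points. Then $\cG^*\otimes\Omega_Y$ is small too, as one sees by replacing $\tau$ with its inverse.

\begin{theorem}[\cite{Te}, \S2; \cite{HL}, Theorem 3.29]\label{Tel}
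Let $Y$ be projective over an affine variety, with an ample equivariant line bundle $\cL$. Suppose that \eqref{Win} holds whenever $\tau$ has negative weight on $\cL_y$. Then $H^*(Y,\cG)^R=H^*(Y^{ss},\cG)^R$.
\end{theorem}

Indeed, along a Kempf--Ness stratum with normal bundle $N$, condition \eqref{Win} is the usual requirement that $\cG\otimes\det N$ have negative weights.

The next lemma is a form of the theorem of Van den Bergh \cite{VdB}. The use of the flag variety in its proof is in the spirit of \cite{HLS}.

\begin{lemma}\label{CM}
Let $R$ be connected, $Y$ connected and affine, and $\cG$ small. Suppose that $\cP=H^0(Y,\cG)^R\ne0$. Then general orbits in $Y$ are closed with finite stabilizers, and $\cP$ is a Cohen--Macaulay $\C[Y]^R$-module of dimension $\dim Y-\dim R$.
\end{lemma}

\begin{proof}
Let $B$ be a Borel subgroup. Polarize $Y'=Y\times R/B$ by a generic dominant character. A closed semistable orbit has a reductive stabilizer inside a Borel subgroup, and the character is trivial on its identity component. Only finitely many tori occur in this way, up to conjugacy. So all semistable points have finite stabilizers. The stack $\mathcal Y=[Y'^{ss}/R]$ is thus smooth, Deligne--Mumford, and proper over $Y\git R$.

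Both $\cG$ and $\cG^*\otimes\Omega_{Y'}$ are small on $Y'$, because the weight of $\Omega_{R/B}^{1/2}$ is at most $\rho_{T(R/B)}$ in absolute value. By Theorem \ref{Tel}, the cohomology of $\cG$ on $\mathcal Y$ is $\cP$, in degree $0$. That of $\cG^*\otimes\Omega_{\mathcal Y}$ is $\cP'=H^0(Y,\cG^*\otimes\Omega_Y)^R$, in degree $\dim R/B$. So the Grothendieck dual of $\cP$ is $\cP'[\dim Y-\dim R]$. This proves the second assertion.

For the first, take a general closed orbit $Ry$. Its slice is the sum of a trivial representation and a representation $N$ of $R_y^0$ with no non-constant invariants. The bundle $\cG_y\otimes\mathcal O_N$ is small for $R_y^0$. It has a non-zero invariant section, obtained from the leading Taylor term of an element of $\cP$.

Apply what we have proved to $N$. We get $\dim N=\dim R_y$, together with a perfect pairing between the corresponding spaces $\cP$ and $\cP'$. The pairing is invariant under dilations of $N$. The first space has degrees $\ge0$, and the second has degrees $\ge\dim N$. Hence $N=0$ and $R_y$ is finite.
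\end{proof}

\section{Uniqueness for strongly tempered models}\label{SecUniq}

In this section we assume the hypotheses of Theorem \ref{Uniq}.

\subsection{Semistable points}
Let $Q$ be a parabolic subgroup of $G$, with Levi factor $L$ and Lie algebra $\fq=\fl\oplus\fn^-$. Fix an ample equivariant line bundle on $X\times G/Q$, and put
$$Z_X=\{(y,\fq')\in(X\times G/Q)^{ss}:\ \mu(y)\in\fq'\}.$$
The Levi component of $\mu(y)$ gives a map $Z_X\to\fl\git L$.

\begin{lemma}\label{Geo}
The numbers $d$ and $s$ of Theorem \ref{Uniq} are finite. The variety $Z_X$ is smooth and affine, and $Z_X\git G\to\fl\git L$ is finite, with at most $d$ points in each fibre. If $z\in Z_X$ has a closed orbit, a finite stabilizer, and a regular semisimple image in $\fl\git L$, then $|G_z|=s$.
\end{lemma}

\begin{proof}
We use the fact that the image of $d\mu_y$ is $\g_y^\perp$.

If $(y,\fq)\in Z_X$ has a closed orbit, then $Q_y$ is reductive, so $\fn^-_y=0$. This condition is open and invariant, so it holds on all of $Z_X$. Hence the equations $\mu(y)\in\fq'$ are transversal. Thus $Z_X$ is smooth of dimension $\dim X$, and at a fixed point of a cocharacter its tangent weights are those of $X$. By \eqref{ST2}, $\mathcal O$ is small. Apply Lemma \ref{CM} to saturated affine open sets $Z'\subset Z_X$. On each component, general orbits are closed with finite stabilizers, and the quotient has dimension $\operatorname{rk}G$.

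Let $\widetilde Z'\to Z'$ parametrize the Borel subalgebras $\fb\subset\fq'$ containing $\mu(y)$. Polarize it by a generic dominant character. As in Lemma \ref{CM}, semistable points have finite stabilizers, so $X\to\fb^*$ is submersive at them. The fibres of $\widetilde Z'^{ss}$ over the abstract Cartan subalgebra therefore have dimension $\dim X-\dim B+\dim G/B=\dim G$. So $\widetilde Z'^{ss}\git G$ is quasi-finite over that subalgebra. It is projective over $Z'\git G$. It also maps onto $Z'\git G$, since stable points of $Z'$ lift to semistable points. Hence $Z_X\git G\to\fl\git L$ is quasi-finite.

Take first $Q=G$ and the trivial bundle. The map $X\git G=X_0\git H\to\g\git G$ is quasi-finite and positively graded, hence finite. It is dominant for reasons of dimension. This gives the assertion on $d$ and $s$.

In general, $Z_X\git G$ is projective over $X\git G$. So it is finite over $\fl\git L$, and $Z_X$ is affine. A point above a general $\nu\in\fl$ is conjugate to a point $(y,\fq)$ with $\mu(y)=\nu$. There are at most $d$ orbits of such points. Their stabilizers lie in the torus $G_\nu\subset Q$ and have order $s$. Every component dominates the normal variety $\fl\git L$, so all fibres have at most $d$ points.

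Finally, let $z$ be as in the statement. The map $Z_X\to\fl\git L$ is submersive at $z$. By dimensions it identifies the slice at $z$ with the tangent space of the base, on which $G_z$ acts trivially. By Luna's slice theorem, nearby points have stabilizers conjugate to $G_z$. Hence $|G_z|=s$.
\end{proof}

\subsection{Lowest $K$-types}
Fix a Cartan subalgebra of $\fk$ and a system of positive roots, with half sum $\rho_c$. Let $\Pi$ be the sum of the segments $[-\beta/2,\beta/2]$ over the pairs $\pm\beta$ of weights of $\fp$. Its support function is $\rho_\fp/2$.

For a highest weight $\varpi$ of a $K$-type, write $\varpi+\rho_c=\lambda+z$, where $z$ is the nearest point of $\Pi$. Then $\lambda$ is Vogan's parameter of the $K$-type \cite[\S1]{SV}. It is rational, and we call $|\lambda|$ the norm of the type.

Take $\lambda$ from a $K$-type of $V$ of minimal norm. It gives a $\theta$-stable decomposition $\g=\fn^-\oplus\fl\oplus\fn^+$, and hence a parabolic subgroup $Q$ as above. Subscripts $\fk$ and $\fp$ denote intersections with these spaces. Let $\fa$ be a Cartan subspace of $\fl_\fp$, and put $A_0=\C[\fl_\fp]^{K\cap L}$.

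\begin{theorem}[\cite{Vo}, \S\S4.3, 5.3, 6.5; \cite{De}; \cite{CD}]\label{Vog}
The group $L$ is quasi-split, and $K\cap L$ has a finite-dimensional representation $\sigma$ with the following properties.
\begin{enumerate}
\item The highest weights of $\sigma$ are $K$-dominant and have parameter $\lambda$. The representation $\operatorname{Ind}_{K\cap Q}^K\sigma$ maps onto the sum $V_0\ne0$ of the corresponding isotypic components of $V$.
\item The algebra $(\C[\fl_\fp]\otimes\operatorname{End}\sigma)^{K\cap L}$ contains a graded polynomial subalgebra $A\supset A_0$, finite of rank $\dim\sigma$ over $A_0$.
\end{enumerate}
\end{theorem}

Let us explain how this follows from the references. Up to a twist by $\det\fn^+_\fp$, the representation $\sigma$ is the sum of all fine types containing a given character $\delta$ of $Z_{K\cap L}(\fa)$. It induces the lowest $K$-types of a standard module containing $V$, and these have multiplicity one. This gives (1).

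Let $\mathsf W$ be the Weyl group of $\fa$ in $L$. The stabilizer of $\delta$ is $\mathsf W_\delta=\mathsf W^0_\delta\rtimes R_\delta$, where $\mathsf W^0_\delta$ is a reflection group. There are $|R_\delta|$ fine types containing $\delta$, each of dimension $|\mathsf W/\mathsf W_\delta|$. By \cite{De,CD}, the Harish-Chandra homomorphisms identify the endomorphism algebra of $U(\fl)\otimes_{U(\fl_\fk)}\sigma$ with
$$(\C[\fa]\otimes\operatorname{End}\C[R_\delta])^{\mathsf W_\delta}\cong\C[\fa]^{\mathsf W_\delta^0}\rtimes R_\delta .$$
The associated graded map is restriction to $\fa$. It is injective, so it is an isomorphism as well. We take $A=\C[\fa]^{\mathsf W^0_\delta}$.

The face of $\Pi$ on which $\lambda$ is maximal is the analogous polytope for $\fl$, translated by $\frac12\det\fn^+_\fp$. So by (1) every weight of $\sigma$ has the form
\begin{equation}\label{Wt}
\lambda+\tfrac12\det\fn^+_\fp-\tfrac12\det\fn^+_\fk+\nu,\qquad\langle\nu,\tau\rangle\le\tfrac12(\rho_{\fl_\fp}-\rho_{\fl_\fk})(\tau)\ \text{ for all }\tau .
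\end{equation}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{Uniq}]
Take $V_0$ from Theorem \ref{Vog}. Put $Y=\Lambda\times K/(K\cap Q)$. Let $\mathcal K$ be the Koszul complex on $Y$ for the equations $\mu(y)\in\fq'$, with terms
$$\mathcal K_j=\cE\otimes\sigma\otimes\textstyle\bigwedge^j\fn^-_\fp .$$
Put $\cP=\mathbb H^0(Y,\mathcal K)^K$.

\emph{Step 1. We have $m(\pi)\le\dim\cP/A_+\cP$.}

Let $\Delta$ be the derived direct image of $\sigma$ under $K\times^{K\cap Q}\fq_\fp\to\fp$. It is a complex of graded equivariant $\C[\fp]$-modules, and $A$ acts on it through $\fq_\fp\to\fl_\fp$. The Koszul resolution builds $\Delta$ from $\C[\fp]\otimes\operatorname{Ind}\sigma$ and from shifts of the free modules on $R^i\operatorname{Ind}(\sigma\otimes\bigwedge^j\fn_\fp^-)$, $j>0$.

Let $\varpi'$ be a highest weight of one of the latter. By Bott's theorem, $\varpi'+\rho_c$ is Weyl conjugate to $\lambda+z-\beta$. Here $z$ lies on the face of $\Pi$ where $\lambda$ is maximal, and $\beta$ is a weight of $\bigwedge^j\fn^+_\fp$. The point $z-\beta$ lies in $\Pi$ but not on this face. So the distance from $\lambda+z-\beta$ to $\Pi$ is less than $|\lambda|$, and these $K$-types do not occur in $V$.

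It follows that morphisms $\Delta\to\gr V$ of degree $k$ in the derived category are the same as $K$-maps $\operatorname{Ind}\sigma\to\gr_kV$. For $k>0$ these vanish. So the surjection $\operatorname{Ind}\sigma\to V_0$ gives a morphism $\Delta\to\gr V$ whose composition with every element of $A_+$ is zero. The surjection $\C[\fp]\otimes\operatorname{Ind}\sigma\to\gr V$ factors through it.

Take the derived tensor product with $H^0(\Lambda,\cE)$, and then $K$-invariants in degree zero. We obtain a surjection
$$\cP/A_+\cP\longrightarrow\big(\gr V\otimes_{\C[\fp]}H^0(\Lambda,\cE)\big)^K .$$
Now apply Theorem \ref{Main}.

\emph{Step 2. Restriction to the semistable locus.}

The Lie algebra of $\Gamma$ acts on $\varphi_0$ by $-\frac12\det\widetilde W^++\chi$, where $\chi$ comes from the twist in \S\ref{Osc}. Extended by zero on $\fh\cap\fp$, it is a $\theta$-invariant rational character of $H$. The representations $\fk$, $\fh\cap\fk$, $\fh\cap\fp$ and $\g_0\cap\fp$ of $\Gamma$ are orthogonal. So \eqref{Tan} shows that $\cE\otimes\Omega_\Lambda^{-1/2}$ has the weights of $\chi$.

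Let $\cL$ be the ample rational line bundle on $X\times G/Q$ given by $\chi$ and $\lambda$. We use two results of Luna \cite{Lu} for an affine $G$-variety $N$ with a compatible involution. First, $N^\theta\git K\to N\git G$ is finite. Second, a point of $N^\theta$ has a closed $K$-orbit exactly when it has a closed $G$-orbit.

Applied to the affine cone, the first result shows that $K$-semistability and $G$-semistability agree on $Y$. So $Z=Y\cap Z_X$ is the zero locus of the Koszul equations in $Y^{ss}$. It is affine, and $Z\git K$ is finite over $\operatorname{Spec}A_0$, by Lemma \ref{Geo}. The equations are transversal, as we see by taking $\theta$-fixed parts in the proof of that lemma.

Consider a cocharacter $\tau$ with a fixed point in $Y$. After conjugation, the point is $(y,\fq)$ and $\tau$ lies in our maximal torus. By \eqref{Wt}, the weights of $\mathcal K_j\otimes\Omega_Y^{-1/2}\otimes\cL^{-1}$ there are at most
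$$\rho_{\fn^+_\fp}+\tfrac12(\rho_{\fl_\fp}-\rho_{\fl_\fk})=\tfrac12(\rho_\fp-\rho_{\fl_\fk}).$$
On the other hand, \eqref{ST2} gives
$$\rho_{TY}-\rho_\fk>\tfrac12\rho_\g+\rho_{\fn^+_\fk}-\rho_\fk=\tfrac12(\rho_\fp-\rho_{\fl_\fk}).$$
So Theorem \ref{Tel} applies to every $\mathcal K_j$, and
$$\cP=H^0(Z,\cG)^K,\qquad\cG=\cE\otimes\sigma .$$

\emph{Step 3. The module $\cP$ is projective over $A$.}

At a fixed point in $Z$ the weight of $\cL$ is zero, by semistability. By \eqref{Wt} and adjunction, the weights of $\cG\otimes\Omega_Z^{-1/2}$ are at most $\frac12(\rho_{\fl_\fp}-\rho_{\fl_\fk})$. Moreover
$$\rho_{TZ}-\rho_\fk=\rho_{TY}-\rho_{\fn_\fp^+}-\rho_\fk>\tfrac12(\rho_{\fl_\fp}-\rho_{\fl_\fk}).$$
So $\cG$ is small on $Z$. Since $\dim\Lambda=\frac12(\dim G+\operatorname{rk}G)$ and $L$ is quasi-split,
$$\dim Z-\dim K=\tfrac12(\dim\fl_\fp-\dim\fl_\fk+\operatorname{rk}G)=\dim\fa .$$
Apply Lemma \ref{CM} to $K^0$ and to the components of $Z$, and take invariants under $K/K^0$. We find that $\cP$ is zero or maximal Cohen--Macaulay over $A_0$, and hence over $A$. As $A$ is a polynomial ring, $\cP$ is projective over it. Therefore
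$$m(\pi)\le\operatorname{rank}_A\cP=\frac{\operatorname{rank}_{A_0}\cP}{\dim\sigma}.$$

\emph{Step 4. The rank.}

Discard the components of $Z$ on which all elements of $\cP$ vanish. By Lemma \ref{CM}, a general fibre of the rest over $\operatorname{Spec}A_0$ is a finite union of closed $K$-orbits with finite stabilizers. It is reduced, by generic smoothness. Each orbit contributes at most $\dim\sigma$ to $\operatorname{rank}_{A_0}\cP$. So it suffices to show that there are at most $ds$ orbits.

Represent an orbit by $z=(y,\fq)$, where the Levi component $\nu$ of $\mu(y)$ is a general element of $\fa$. Then $\nu$ is regular in $\fl$, because $L$ is quasi-split. The orbit $Gz$ is closed, and $G_z$ embeds $\theta$-equivariantly in the torus $L_\nu$. Since $K_z$ is finite, the image of $\g_z$ lies in $\fa$.

This image is orthogonal to the Levi component of $d\mu_y(v)$, for every $v$ tangent to the fibre of $Z$ over $\fq$. By generic smoothness and $K\cap L$-equivariance, these components fill $\fl_\fp$. Hence $\g_z=0$, and $|G_z|=s$ by Lemma \ref{Geo}.

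By the same lemma, our $K$-orbits lie in at most $d$ closed $G$-orbits. If $gz$ is fixed by $\theta$, then $g^{-1}\theta(g)\in G_z$, and this element determines the coset $Kg$. So each of these $G$-orbits contains at most $s$ of our $K$-orbits.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Shal}]
The complexified data are $G=GL_{2n}$, $H=GL_n$, $W_\C=\C^n\oplus(\C^n)^*$, or the product of two copies of these. Here $\g^e\cong\fh\oplus\fh$, so \eqref{ST} holds and $\dim X=4n^2+2n$.

After conjugation, the slice consists of the matrices $\left(\begin{smallmatrix}A&B\\1&A\end{smallmatrix}\right)$. After rescaling, the equations of $X_0$ say that $2A=vv^*$, where $(v,v^*)\in W_\C$. Put $B'=B-A^2$. The characteristic polynomial of the matrix is
$$\det(z^2-B'-z\,vv^*)=\det(z^2-B')\,\big(1-z\,v^*(z^2-B')^{-1}v\big).$$
Its even part gives the characteristic polynomial of $B'$. Its odd part then gives the numbers $v^*B'^iv$. For general values, the triples $(B',v,v^*)$ with these invariants form one free $GL_n$-orbit. So $d=s=1$.

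In case (1), $\omega$ is realized on the Schwartz space of $F^n$. Evaluation at $0$ maps it onto a character of $H_\R U$, whose restriction to $H_\R$ can be prescribed by the choice of the twist. Composition with this map embeds the twisted Shalika functionals in a space of dimension at most one.
\end{proof}

\end{document}
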